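\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cs}{\mathscr{C}}

\begin{document}
\title[The Tate conjecture for covers of the plane]{The Tate conjecture for cyclic quintic surfaces and related covers of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tate conjecture, over finitely generated fields, for smooth surfaces $w^d=f(x_0,x_1,x_2)$ of degree $d\leq 6$ prime to the characteristic, and for abelian covers of the plane, of degree prime to the characteristic, branched along a quintic that contains at most one line. The geometric genus of these covers is unbounded. With the exception of the sextics, all these surfaces are shown to have Chow motives of abelian type. The proof rests on an explicit rational equivalence, obtained from the pencil of lines through the generic point of the plane. We deduce the conjecture of Birch and Swinnerton-Dyer for the Jacobians of the curves $f(x,y)=t^n$ over global function fields, where $f$ is any polynomial of degree at most four.
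\end{abstract}

\maketitle

\section*{Introduction}

We establish the following cases of the Tate conjecture for divisors.

\begin{introthm}\label{thm:main}
Let $X$ be a smooth projective geometrically connected surface over a finitely generated field $k$. Suppose that $X_{\bar k}$ is birational to one of the following:
\begin{enumerate}
\item a smooth surface $w^d=f(x_0,x_1,x_2)$ in $\PP^3$, where $d\leq 6$ is invertible in $k$;
\item an abelian cover of $\PP^2$, of degree invertible in $k$, unramified outside a reduced quintic curve that contains at most one line;
\item a surface $w^n=f(x,y)$, where $\deg f\leq 4$ and $n$ is invertible in $k$;
\item a surface $w^q-w=f(x,y)$, where $\deg f\leq 4$, the characteristic $p$ of $k$ is odd, and $q$ is a power of $p$.
\end{enumerate}
Then, for every prime $\ell$ invertible in $k$, the classes of divisors on $X$ span the Galois invariants in $H^2(X_{\bar k},\Q_\ell(1))$.
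\end{introthm}

The quintics in (1) have geometric genus $4$ and depend on $12$ moduli. The sextics have geometric genus $10$ and depend on $19$. In the other three cases the geometric genus is unbounded. No member of these families is assumed to be general. Projection to the $w$-line in (3) and (4) gives:

\begin{introcor}\label{cor:bsd}
Let $\F$ be a finite field of characteristic $p$, and let $f\in\F[x,y]$ have degree at most $4$. Let $C$ be a smooth projective geometrically connected curve over $\F(t)$, birational either to $f(x,y)=t^n$ with $p\nmid n$, or to $f(x,y)=t^q-t$ with $p$ odd and $q$ a power of $p$. Then the Jacobian of $C$ satisfies the conjecture of Birch and Swinnerton-Dyer, and its Tate--Shafarevich group is finite.
\end{introcor}

Two groups of earlier results are closest to ours.
\begin{enumerate}
\item The conjecture holds for surfaces dominated by a product of curves, by the theorems of Tate, Zarhin, Mori and Faltings on homomorphisms of abelian varieties; see \cite[\S5]{Tate}. This covers Fermat surfaces \cite{SK}, and the Kummer and Artin--Schreier towers of Berger \cite{Berger} and of Pries and Ulmer \cite{PU}. Those towers are defined by equations with separated variables.
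\item It holds for K3 surfaces. In odd characteristic the proof was completed by Madapusi Pera \cite{MP}, after work of Nygaard, Ogus, Maulik and Charles. His method has been extended to other families with $h^{2,0}=1$ \cite{HYZ}. It uses the Kuga--Satake construction, which needs that condition on $h^{2,0}$.
\end{enumerate}
We use (1) throughout, and (2) only for the sextics.

\subsection*{Motives of abelian covers}
The Kuga--Satake construction relates the cohomology of a K3 surface to that of an abelian variety, and the argument of \cite{MP} avoids having to know that this relation comes from an algebraic cycle. For our surfaces we construct the corresponding cycles.

Let $k$ be algebraically closed, and let $n$ be invertible in $k$. A connected cyclic cover of $\PP^2$ of degree $n$ is given birationally by
\[
w^n=\Phi,\qquad \Phi=\prod_iF_i^{m_i},
\]
where the $F_i$ are pairwise non-proportional irreducible forms, $0<m_i<n$, and $n\mid\deg\Phi$. The \textbf{type} of the cover is the unordered list of elements of $\Z/n$ in which each $m_i$ is repeated $\deg F_i$ times. In other words, it is the list of local exponents along a general line. We call the type \textbf{admissible} if it satisfies one of the following conditions:
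\begin{itemize}
\item[(A1)] it has at most four entries;
\item[(A2)] it has the form $(a,a,b,b,c)$;
\item[(A3)] it has the form $(a,a,b,b,c,c)$, with $a+b+c=0$.
\end{itemize}
Here $a,b,c$ need not be distinct. A connected abelian cover, of degree invertible in $k$, is \textbf{admissible} if each of its cyclic quotients has admissible type.

\begin{introthm}\label{thm:motive}
Let $X$ be a smooth projective connected surface over an algebraically closed field. Suppose that it is rationally dominated by an admissible cover of $\PP^2$, or by an irreducible surface as in Theorem \ref{thm:main}(4). Then the rational Chow motive of $X$ is a direct summand of a finite sum of motives of curves and of products of two curves. In particular, it is finite-dimensional in the sense of Kimura \cite{Kimura}.
\end{introthm}

\begin{introcor}\label{cor:finite}
Let $X$ be a smooth projective surface over a finite field $\F$ such that $X_{\bar\F}$ is as in Theorem \ref{thm:motive}. Then $\operatorname{Br}(X)$ is finite, rational and numerical equivalence agree on $X$ with $\Q$-coefficients, and $K_i(X)\otimes\Q=0$ for $i>0$.
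\end{introcor}

Over $\mathbb{C}$, the reason to expect Theorem \ref{thm:motive} is van Geemen's half twist \cite{vG}, which turns certain Hodge structures of weight two with complex multiplication into Hodge structures of weight one. Van Geemen and Izadi \cite{vGI} determined when it exists for cyclic hypersurfaces, and used it to construct Kuga--Satake correspondences for cyclic cubic fourfolds; see also \cite{Lat}. That construction passes through an auxiliary Fano variety. Such auxiliary varieties are also available for some of our surfaces. For example, $u^2+f(x,y)=t$ is a family of del Pezzo surfaces when $f$ is a general quartic. We know of no comparable construction for the cyclic quintic, and our proof does not use one.

\subsection*{Lines with an involution}
Consider $X\colon w^5=f$, with $f$ a general quintic in characteristic $0$. Some lines meet the curve $f=0$ in five points that are permuted by an involution. These are the lines on which Hermite's skew invariant of the binary quintic vanishes, and they form a curve of degree $45$ in the dual plane. The preimage of such a line in $X$ is a double cover of a genus $2$ curve with no moduli. The fibers of these double covers are therefore parametrized, through a correspondence, by a product of two curves.

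A general point $\eta\in X$ lies in $45$ of these fibers, say $\eta+\eta_i$. We show that
\[
\sum_{i=1}^{45}(\eta+\eta_i)=30\,\eta
\]
in $\CH_0(X)_\Q$, up to a class invariant under the covering group. The decomposition of the diagonal of Bloch and Srinivas \cite{BS} then gives Theorem \ref{thm:motive} for $X$. Section \ref{sec:relation} proves a version of this identity for types (A2) and (A3), in any characteristic and with no restriction on the singularities of the branch curve. The idea of moving a point along special lines through it goes back to Roitman \cite{Roitman}.

\subsection*{Further remarks}
These results fall well short of the Tate conjecture for arbitrary surfaces, or even for arbitrary quintics. They supply new families of examples, and the method depends on the covering group. It does not handle all abelian covers branched along a quintic with two or more lines. Nor does it show that the motive of a general K3 double plane is of abelian type, which is why the sextics are absent from Theorem \ref{thm:motive}.

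A recent preprint \cite{OAI} proves the Hodge conjecture for abelian varieties of CM type. By a theorem of Milne, this implies the Tate conjecture for all abelian varieties over finite fields; see \cite{MilneReport}. Granting this, Theorem \ref{thm:motive} gives the Tate conjecture in every codimension for arbitrary products of the surfaces in Corollary \ref{cor:finite}. Nothing below depends on \cite{OAI}.

\subsection*{Notational conventions}
Chow groups and motives have rational coefficients. If a finite group $H$ acts on a $\Q$-vector space, then $e_H$ denotes the average over $H$. Unless we say otherwise, $k$ is algebraically closed.

\section{Zero-cycles and motives}\label{sec:motives}

\subsection{}
Fix a class $\Cs$ of smooth projective connected surfaces over $k$ that contains all products of two curves. Except in the treatment of the sextics, $\Cs$ will consist of these products alone.

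Let $X$ be a smooth projective connected surface, let $\Omega$ be an algebraic closure of $k(X)$, and let $\eta\in X(\Omega)$ be the geometric generic point. Define
\[
Z(X)\subset\CH_0(X_\Omega)
\]
to be the span of the classes $\Gamma_*[y]$, for $S\in\Cs$, $\Gamma\in\CH^2(S\times X)$ and $y\in S(\Omega)$. Note that $S$ and $\Gamma$ are defined over $k$. Correspondences over $k$ preserve these subspaces. We say that $X$ is \textbf{generated by $\Cs$} if $\eta\in Z(X)$.

\begin{lem}\label{lem:quot}
\mbox{}
\begin{enumerate}
\item If $X$ is generated by $\Cs$, then so is every surface that it dominates rationally. In particular, the property is birational.
\item Let a finite group $H$ act faithfully on $X$. If a smooth model of $X/H$ is generated by $\Cs$, then $e_H\eta\in Z(X)$.
\item Let a finite abelian group $G$ act faithfully on $X$. Suppose that a smooth model of $X/H$ is generated by $\Cs$ whenever $G/H$ is cyclic. Then $X$ is generated by $\Cs$.
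\end{enumerate}
\end{lem}
\begin{proof}
The closure of the graph of a dominant rational map $X\dashrightarrow X'$ sends $\eta$ to the generic point $\eta'$ of $X'$. If $X'$ is a model of $X/H$, its transpose sends $\eta'$ to $|H|e_H\eta$. This proves (1) and (2). For (3), each primitive idempotent of $\Q[G]$ is a linear combination of the $e_H$ with $G/H$ cyclic, and hence so is $1$.
\end{proof}

\begin{lem}\label{lem:family}
Let $\Omega_1\subset\Omega$ be an algebraically closed subfield of transcendence degree $1$ over $k$. Let $C$ be a smooth projective curve over $k$, and let $\Gamma_1\in\CH^2((C\times X)_{\Omega_1})$. Then $\Gamma_{1*}[y]\in Z(X)$ for every $y\in C(\Omega)$.
\end{lem}
\begin{proof}
We may replace $C$ by the component containing $y$. The cycle $\Gamma_1$ is defined over a subfield $k(B)\subset\Omega_1$, where $B$ is a smooth projective curve over $k$. Let $\Gamma\in\CH^2(B\times C\times X)$ be its closure, and let $y'\in B(\Omega)$ be the point given by $k(B)\subset\Omega$. The class $\Gamma_*[(y',y)]$ is the pull-back of $\Gamma$ along the map $X_\Omega\to B\times C\times X$ defined by $(y',y)$. This map factors through $(C\times X)_{\Omega_1}$, so the class equals $\Gamma_{1*}[y]$.
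\end{proof}

The next argument is that of \cite{BS}.

\begin{prp}\label{prp:diagonal}
Suppose that $X$ is generated by $\Cs$. Then $h(X)$ is a direct summand of $h(B)\oplus\bigoplus_ih(S_i)$, for finitely many $S_i\in\Cs$ and a smooth projective curve $B$, possibly disconnected.
\end{prp}
\begin{proof}
Set $K=k(X)$. A relation $\eta=\sum_i\Gamma_{i*}[y_i]$ holds over some finite extension $L/K$. Push it forward to $X_K$ and divide by $[L:K]$. We obtain $\eta=\sum_i\Gamma_{i*}z_i$ in $\CH_0(X_K)$, with $z_i\in\CH_0(S_{i,K})$.

Let $\Gamma_i'\in\CH^2(X\times S_i)$ be the closure of $z_i$. The cycle $\Delta_X-\sum_i\Gamma_i\circ\Gamma_i'$ vanishes over the generic point of the first factor. By the localization sequence it equals $(\nu\times1)_*\delta$, where $\nu\colon B\to X$ is the normalization of a curve and $\delta\in\CH^1(B\times X)$. Thus the identity of $h(X)$ is $\sum_i\Gamma_i\circ\Gamma_i'+\delta\circ\nu^*$.
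\end{proof}

\begin{cor}\label{cor:tate}
Let $X$ be defined over a finitely generated field $k_0$, and suppose that $X_{\bar k_0}$ is generated by $\Cs$. Suppose that the members of $\Cs$ satisfy the Tate conjecture for divisors over all sufficiently large finite extensions of $k_0$. Then $X$ satisfies the Tate conjecture.
\end{cor}
\begin{proof}
The varieties and cycles in the proof of (\ref{prp:diagonal}) are defined over a finite extension $k'/k_0$, which we may take to be large. For an invariant class $\theta\in H^2(X_{\bar k_0},\Q_\ell(1))$, we have
\[
\theta=\sum_i\Gamma_{i*}\Gamma'_{i*}\theta+\delta_*\nu^*\theta.
\]
The classes $\Gamma'_{i*}\theta$ and $\nu^*\theta$ are invariant over $k'$, and so are $\Q_\ell$-linear combinations of divisor classes. Hence $\theta$ lies in the span of the divisors on $X_{k'}$. Pushing forward to $X$ and dividing by $[k':k_0]$ finishes the proof.
\end{proof}

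\section{Lines through the generic point}\label{sec:lines}

\subsection{}
Let $D\subset\PP^2$ be a reduced curve, and let $U\to\PP^2\smallsetminus D$ be a connected \'etale cover with finite abelian group $G$. Let $X$ be the minimal resolution of the normalization of $\PP^2$ in $k(U)$. It contains $U$, and $G$ acts on it. Write $x\in\PP^2(\Omega)$ for the image of $\eta$.

For a line $L\subset\PP^2_\Omega$ through $x$, let $Y_L$ be the smooth compactification of $U|_L$. It comes with a map $\iota\colon Y_L\to X_\Omega$, and we regard $\eta$ as a point of $Y_L$.

We call $L$ \textbf{special} if it lies on a proper closed $k$-subvariety of the dual plane. Equivalently, it is defined over an algebraically closed subfield $\Omega_1\subset\Omega$ of transcendence degree $1$ over $k$. A line through a $k$-point is special. By Bertini's theorem, so is a line that is not transverse to $D$.

\begin{lem}\label{lem:special}
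Let $C\to\PP^1$ be a $G$-cover of smooth projective curves over $k$, with $C$ possibly disconnected. Suppose that $L$ and a finite map $g\colon L\to\PP^1$ are defined over a field $\Omega_1$ as above. Let $\tilde g\colon Y_L\to C_\Omega$ be a $G$-equivariant map covering $g$. Then $\iota_*\tilde g^*[y]\in Z(X)$ for all $y\in C(\Omega)$.
\end{lem}
\begin{proof}
Over a dense open subset of $L$ defined over $\Omega_1$, the map $\tilde g$ is an isomorphism between the $G$-torsors $Y_L$ and $g^*C$. Both torsors are defined over $\Omega_1$, and their isomorphisms are the sections of a finite \'etale cover. Such a cover acquires no new sections under an extension of algebraically closed fields. So $\tilde g$ is defined over $\Omega_1$, and (\ref{lem:family}) applies to $(\tilde g,\iota)_*[Y_L]$.
\end{proof}

\subsection{}\label{sub:cyclic}
From here to the end of Section \ref{sec:relation}, we take $G=\mu_n$ with $n$ invertible in $k$, and the cover is $w^n=\Phi=\prod F_i^{m_i}$ as in the introduction. Put $D=\{\prod F_i=0\}$ and $N=\deg D$, and write $\deg\Phi=nd$. Then $U$ is the quotient of
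\[
\{(u,w)\in\mathbb{A}^3\times\mathbb{A}^1: w^n=\Phi(u)\neq0\}
\]
by the scaling $(u,w)\mapsto(\lambda u,\lambda^dw)$. Choose a representative $(v,w_0)$ of $\eta$.

By Kummer theory, a $\mu_n$-cover of $\PP^1_\Omega$ unramified outside $\{0,1,\infty\}$ is defined over $k$. Taking $g$ to be an isomorphism in (\ref{lem:special}), we find:

\begin{lem}\label{lem:three}
If $L$ is a special line through $x$ and $Y_L\to L$ has at most three branch points, then $\eta\in Z(X)$.\qed
\end{lem}

\subsection{}\label{sub:roots}
Choose a plane $W\subset\Omega^3$ complementary to $v$. The lines through $x$ are parametrized by $\PP(W)$. For $e\in W$, the binary form $F_i(sv+te)/F_i(v)$ in $(s,t)$ is monic in $s$, and the coefficient of the term containing $t^j$ is a form of degree $j$ in $e$.

Let $P$ be the normalization of $\PP(W)$ in a common splitting field of these forms. It is a smooth projective connected curve over $\Omega$. Let $M$ be the pull-back of $\mathcal{O}(1)$ to $P$, and set $m=\deg M>0$. We now regard $e$ as the tautological, nowhere vanishing section of $W\otimes M$. The roots of the forms above are integral over $P$, and so are sections
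\[
r_1,\ldots,r_N\in H^0(P,M).
\]
If $a_j$ denotes the exponent $m_i$ of the component to which $r_j$ belongs, then
\begin{equation}\label{eq:factor}
\Phi(sv+te)=\Phi(v)\prod_{j=1}^N(s-r_jt)^{a_j}.
\end{equation}

For $y\in P(\Omega)$, write $L_y$ for the corresponding line. It is special whenever two of the $r_j(y)$ coincide. The generic point of $P$ gives a line that is generic over $k$, so the sections $r_j$ are pairwise distinct.

\begin{prp}\label{prp:four}
If $N\leq4$, then $\eta\in Z(X)$.
\end{prp}
\begin{proof}
If $N\leq3$, apply (\ref{lem:three}) to the line joining $x$ to a $k$-point. If $N=4$, the section $r_1-r_2$ has a zero $y$, because $m>0$. Apply (\ref{lem:three}) to $L_y$.
\end{proof}

\section{A relation between zero-cycles}\label{sec:relation}

\subsection{}
Suppose that the type is (A2) or (A3). Number the roots so that $a_1=a_2=a$ and $a_3=a_4=b$, the remaining exponents being equal to $c$. Set
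\[
q_1=(s-r_1t)(s-r_2t),\qquad q_2=(s-r_3t)(s-r_4t).
\]
In case (A2), set $q_3=(s-r_5t)^2$ and $\Theta=(s-r_5t)^d$. In case (A3), the integer $d=2(a+b+c)/n$ is even, and we set $q_3=(s-r_5t)(s-r_6t)$ and $\Theta=q_3^{d/2}$. In both cases (\ref{eq:factor}) becomes
\begin{equation}\label{eq:phi}
\Phi(sv+te)=\Phi(v)\Bigl(\frac{q_1}{q_3}\Bigr)^a\Bigl(\frac{q_2}{q_3}\Bigr)^b\,\Theta^n.
\end{equation}
Modulo $n$, the non-zero exponent $c$ is $-2(a+b)$ or $-(a+b)$. So the group
\[
H=\{\zeta^{a+b}:\zeta\in\mu_n\}
\]
is non-trivial. We will prove:

\begin{prp}\label{prp:key}
We have $\eta-e_H\eta\in Z(X)$.
\end{prp}

The proof is completed after (\ref{lem:fiber}). We first remove a degenerate case.

\subsection{}\label{sub:nobase}
Suppose that, for some $y\in P(\Omega)$, the three forms $q_j$ have a common zero on $L_y$. Then $L_y$ is special. Cancelling the common linear factor in (\ref{eq:phi}), we see that $Y_{L_y}\to L_y$ has at most three branch points. So $\eta\in Z(X)$ by (\ref{lem:three}), and (\ref{prp:key}) follows.

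From now on we assume that \emph{the forms $q_1,q_2,q_3$ have no common zero on any $L_y$.}

\subsection{}
Since each $q_j$ is monic in $s$, we can write
\[
q_2-q_1=t(\alpha s-\beta t),\qquad q_3-q_1=t(\alpha's-\beta't),
\]
with $\alpha,\alpha'\in H^0(P,M)$ and $\beta,\beta'\in H^0(P,M^2)$.

\begin{lem}\label{lem:alpha}
The section $\alpha$ is not identically zero.
\end{lem}
\begin{proof}
Let $L$ be the line attached to a geometric generic point of $P$, and let $\Omega_2$ be the algebraic closure of its field of definition over $k$. The pair $(x,L)$ has transcendence degree $3$ over $k$, so the point $x\in L$ is not defined over $\Omega_2$.

The points of $L\cap D$ are defined over $\Omega_2$. Hence $q_2/q_1$ is a constant multiple of a function on $L$ defined over $\Omega_2$. This function has simple zeros, so it is separable, and its ramification points are defined over $\Omega_2$. It is therefore unramified at $x$. In the local coordinate $\tau=t/s$ at $x$, we have $q_2/q_1=1+\alpha\tau+O(\tau^2)$.
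\end{proof}

\subsection{}\label{sub:partner}
On each line through $x$, consider the second point at which $q_1=q_2$. To follow it over all of $P$, let $E$ be the divisor of common zeros of $\alpha$ and $\beta$. By (\ref{lem:alpha}), its degree $\varepsilon$ is at most $m$. Dividing by the equation of $E$ gives sections
\[
\alpha_0\in H^0(P,M(-E)),\qquad\beta_0\in H^0(P,M^2(-E))
\]
with no common zero. The point in question is $x_y=[\beta_0v+\alpha_0e]\in L_y$. Put
\[
R=q_1(\beta_0,\alpha_0)=q_2(\beta_0,\alpha_0),\qquad R'=q_3(\beta_0,\alpha_0),\qquad\gamma=\alpha'\beta_0-\beta'\alpha_0.
\]
Then $R$ and $R'$ are sections of $M^4(-2E)$, while $\gamma$ is a section of $M^3(-E)$. Evaluating $q_3-q_1$ at $(\beta_0,\alpha_0)$ gives
\begin{equation}\label{eq:RR}
R'-R=\alpha_0\gamma.
\end{equation}

By (\ref{sub:nobase}), the sections $R$ and $R'$ have no common zero. So $R/R'$ defines a map $P\to\PP^1$ of degree $4m-2\varepsilon>0$. In particular $\gamma\neq0$. By (\ref{eq:RR}), the fiber of this map above $1$ is the divisor $\dv(\alpha_0)+\dv(\gamma)$, and
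\begin{equation}\label{eq:degrees}
\deg\dv(\alpha_0)=m-\varepsilon,\qquad\deg\dv(\gamma)=3m-\varepsilon.
\end{equation}

\subsection{}\label{sub:xi}
Let $\tilde P\to P$ be the smooth projective $\mu_n$-cover $z^n=R/R'$, which may be disconnected. By (\ref{eq:phi}), the formula
\[
\varphi(y,z)=\bigl(\beta_0v+\alpha_0e,\ w_0\,\Theta(\beta_0,\alpha_0)\,z^{a+b}\bigr)
\]
defines a map to $U_\Omega$ from the part of $\tilde P$ where $RR'\neq0$. Indeed, changing the local trivializations of the line bundles only changes the right hand side by the scaling in (\ref{sub:cyclic}). This map extends to $\varphi\colon\tilde P\to X_\Omega$.

For $y$ with $R(y)=R'(y)$, set $\eta_y=\varphi(y,1)$. If $\alpha_0(y)=0$, then
\[
\eta_y=(\beta_0v,\ \beta_0^dw_0)=\eta.
\]
The cover $\tilde P\to P$ is \'etale above the locus $R=R'$, so the divisor $z^*[1]$ maps isomorphically onto $\dv(\alpha_0)+\dv(\gamma)$. Therefore
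\begin{equation}\label{eq:xi}
\xi:=\varphi_*z^*[1]=(m-\varepsilon)\,\eta+\sum_{y\in\dv(\gamma)}\eta_y,
\end{equation}
where the sum is taken with multiplicities.

The function $z$ is non-constant on every component of $\tilde P$. So $z^*[1]$ is linearly equivalent to $z^*[\zeta]$ for each $\zeta\in\mu_n$. Since $\varphi(y,\zeta z)=\zeta^{a+b}\cdot\varphi(y,z)$, it follows that \emph{the class of $\xi$ in $\CH_0(X_\Omega)$ is invariant under $H$.}

\begin{lem}\label{lem:fiber}
If $\gamma(y)=0$, then $\eta+\eta_y\in Z(X)$.
\end{lem}
\begin{proof}
We first show that $L_y$ is special. We may assume that it is transverse to $D$. Consider the $k$-scheme of lines transverse to $D$, equipped with an ordering of their $N$ points of intersection with $D$. It is finite \'etale over an open subset of the dual plane. The transverse locus of $P$ maps into one of its connected components, say $T$, which is an irreducible surface.

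The ordering determines $q_1,q_2,q_3$ up to scalars, so the condition that they be linearly dependent defines a closed subset $T'\subset T$. On $P$, this condition is $\alpha'\beta-\beta'\alpha=0$. It holds at $y$, but not identically, since $\gamma\neq0$. So $\dim T'\leq1$, and $L_y$ is special. Let $\Omega_1$ be an algebraically closed field of definition of transcendence degree $1$.

We now work on $L=L_y$. The quadratic form $h=t(\alpha_0s-\beta_0t)$ has divisor $[x]+[x_y]$. Both $q_2-q_1$ and $q_3-q_1$ are multiples of $h$, the second because $\gamma(y)=0$. As the $q_j$ have no common zero, they span a base point free pencil, and this pencil contains $h$. It defines a map $g\colon L\to\PP^1$ of degree $2$, of which $[x]+[x_y]$ is a fiber.

The zeros of the $q_j$ lie in $L\cap D$, and so are defined over $\Omega_1$. We can therefore choose the coordinate on $\PP^1$ so that $g$ is defined over $\Omega_1$ and each $\dv(q_j)$ is the fiber above one of $0,1,\infty$. Then
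\[
\Phi(v)(q_1/q_3)^a(q_2/q_3)^b=\psi\circ g
\]
for a function $\psi$ with no zeros or poles outside $\{0,1,\infty\}$. The cover $C\colon\omega^n=\psi$ of $\PP^1$ is defined over $k$, after rescaling $\omega$. By (\ref{eq:phi}), the pair $(g,w/\Theta)$ defines a $\mu_n$-equivariant map $\tilde g\colon Y_L\to C$.

No $q_j$ vanishes at $x$, so $C\to\PP^1$ is \'etale above $g(x)$. Above a neighborhood of $g(x)$, the map $\tilde g$ is thus the base change of $g$. The function $w/\Theta$ takes the value $w_0$ at both $\eta$ and $\eta_y$. Hence
\[
\tilde g^*[\tilde g(\eta)]=\eta+\eta_y,
\]
and (\ref{lem:special}) applies.
\end{proof}

\begin{proof}[Proof of (\ref{prp:key})]
By (\ref{eq:degrees}) and (\ref{eq:xi}),
\[
\sum_{y\in\dv(\gamma)}(\eta+\eta_y)=(3m-\varepsilon)\,\eta+\xi-(m-\varepsilon)\,\eta=2m\,\eta+\xi.
\]
The left hand side lies in $Z(X)$ by (\ref{lem:fiber}). The operator $1-e_H$ preserves $Z(X)$, and it kills $\xi$ by (\ref{sub:xi}). Since $m>0$, the proposition follows.
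\end{proof}

\begin{cor}\label{cor:admissible}
Every admissible cover of $\PP^2$ is generated by products of curves.
\end{cor}
\begin{proof}
By (\ref{lem:quot})(3), we may assume that the cover is cyclic, of degree $n$. We use induction on $n$. The case $n=1$ is clear, and type (A1) is (\ref{prp:four}).

For types (A2) and (A3), the quotient by $H$ is a cyclic cover of degree $n'<n$. Its type is obtained by reducing modulo $n'$ and deleting the zero entries. So it either has the same form as before or has at most four entries. By induction and (\ref{lem:quot})(2), we have $e_H\eta\in Z(X)$. Now apply (\ref{prp:key}).
\end{proof}

\section{The Tate conjecture}\label{sec:tate}

We need two more inputs. The first is an additive version of Section \ref{sec:relation}.

\begin{prp}\label{prp:wild}
Suppose that $k$ has odd characteristic $p$, that $q$ is a power of $p$, and that $f$ is a polynomial on $\mathbb{A}^2$ of degree at most $4$. If the surface $w^q-w=f$ is irreducible, then it is generated by products of curves.
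\end{prp}
\begin{proof}
The non-trivial cyclic quotients of this cover are $w^p-w=\lambda f$, for $\lambda\in\F_q^\times$. So we may assume that $q=p$ and $G=\Z/p$. Write $\eta=(x,w_0)$ with $x\in\mathbb{A}^2(\Omega)$. For $e\in\Omega^2$, expand
\[
f(x+\tau e)-f(x)=c_1\tau+c_2\tau^2+c_3\tau^3+c_4\tau^4,
\]
where $c_j$ is a form of degree $j$ in $e$.

Suppose that $c_3$ and $c_4$ have a common zero in $\PP^1$. Since the highest non-zero $c_j$ has coefficients in $k$, they have a $k$-rational common zero. The line $L$ through $x$ in that direction is special, and $f|_L$ has degree at most $2$. Up to an additive constant, $f|_L$ is then $u^2$, $u$ or $0$, for an affine coordinate $u$ defined over $\Omega_1$. So (\ref{lem:special}), with $g=u$, gives $\eta\in Z(X)$.

Now suppose that $c_3$ and $c_4$ have no common zero. Put
\[
\tau_0=-\frac{c_3}{2c_4},\qquad\rho=\tau(\tau-\tau_0),\qquad\gamma=8c_1c_4^2-4c_2c_3c_4+c_3^3.
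\]
Direct expansion gives
\begin{equation}\label{eq:quartic}
f(x+\tau e)-f(x)=c_4\rho^2+(c_2-c_4\tau_0^2)\rho+\frac{\gamma}{8c_4^2}\,\tau.
\end{equation}
In particular,
\[
h:=f(x+\tau_0e)-f(x)=-\frac{c_3\gamma}{16c_4^3}.
\]
The forms $c_3\gamma$ and $c_4$ have no common zero. So $h$ is a rational function of degree $12$ on $\PP^1$, with divisor of zeros $\dv(c_3)+\dv(\gamma)$.

Map the curve $z^p-z=h$ to $X_\Omega$ by $\varphi(e,z)=(x+\tau_0e,\ w_0+z)$. At the zeros of $h$, put $\eta_e=\varphi(e,0)$. As in (\ref{sub:xi}), the class
\[
\xi=\varphi_*z^*[0]=3\eta+\sum_{e\in\dv(\gamma)}\eta_e
\]
is invariant under $G$.

Let $L$ be the line through $x$ in a direction $e$ with $c_4(e)\neq0$. By (\ref{eq:quartic}), we have $\gamma(e)=0$ if and only if $f|_L=u^2+\kappa$, for a quadratic polynomial $u$ and a constant $\kappa$. The latter is a constructible condition on lines, defined over $k$, and it fails for the generic line because $\gamma\neq0$. So $L$ is special when $\gamma(e)=0$.

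In that case $u$ is unique up to sign, and so is defined over the same field $\Omega_1$ as $L$. It is an affine function of $\rho$. Choose $\kappa_0$ with $\kappa_0^p-\kappa_0=\kappa$. Then $(u,w-\kappa_0)$ maps $Y_L$ equivariantly onto the curve $\omega^p-\omega=u^2$, and $\eta+\eta_e$ is a fiber of this map. By (\ref{lem:special}), it lies in $Z(X)$.

Summing over the nine zeros of $\gamma$ gives $6\eta+\xi\in Z(X)$, and so $\eta-e_G\eta\in Z(X)$. Finally, $e_G\eta\in Z(X)$ by (\ref{lem:quot})(2), because $X/G$ is rational.
\end{proof}

\begin{prp}\label{prp:sextic}
Suppose that $6$ is invertible in $k$, and let $X\colon w^6=f$ be a smooth sextic in $\PP^3$. Then $X$ is generated by the class consisting of the products of curves and the K3 surface $X/\mu_3$.
\end{prp}
\begin{proof}
The quotient $X/\mu_2$ is the triple cover $w^3=f$, which has type (A3). By (\ref{cor:admissible}) and (\ref{lem:quot})(2), both $e_{\mu_2}\eta$ and $e_{\mu_3}\eta$ lie in $Z(X)$. It remains to show that $\pi\eta\in Z(X)$, where $\pi=(1-e_{\mu_2})(1-e_{\mu_3})$.

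Choose a $k$-point on a $k$-line transverse to the branch curve, and let $L$ be the line joining it to $x$. Then $L$ is special and transverse. So $Y_L$ is a smooth plane curve $w^6=f|_L$ over a field $\Omega_1$ of transcendence degree $1$. Let $A$ be the abelian subvariety of its Jacobian cut out by $\pi$, and let $E_0/k$ be the elliptic curve with $j=0$. We claim that $A$ is isogenous to $E_0^4$ over $\Omega_1$.

By lifting the binary sextic $f|_L$ to characteristic $0$ if necessary, and specializing the isogeny, it is enough to check this over $\mathbb{C}$. In a suitable affine coordinate $s$, the holomorphic differentials on $Y_L$ have the basis $s^i\,ds/w^j$, with $2\leq j\leq5$ and $0\leq i\leq j-2$. The image of $\pi$ is spanned by the four with $j=5$. Thus $A$ is the quotient of $\mathbb{C}^4$ by a lattice stable under the scalar action of $\Z[\mu_6]$, which proves the claim.

The divisor class $\pi\eta$ on $Y_L$ lies in $A(\Omega)\otimes\Q$. By the claim, it is a rational combination of images of points of $E_0(\Omega)$ under correspondences defined over $\Omega_1$. So its image in $\CH_0(X_\Omega)$ lies in $Z(X)$ by (\ref{lem:family}).
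\end{proof}

\subsection{}
We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:motive}]
By (\ref{cor:admissible}), (\ref{prp:wild}) and (\ref{lem:quot})(1), the surface $X$ is generated by products of curves. Apply (\ref{prp:diagonal}). Motives of curves are finite-dimensional, and this property passes to sums, tensor products and direct summands \cite{Kimura}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check that the covers in cases (1)--(3), other than the sextics, are admissible.

In case (1), the type has at most four entries if $d\leq4$, and is $(1,1,1,1,1)$ if $d=5$. In case (2), the degrees of the components of the quintic are $(5)$, $(4,1)$, $(3,2)$ or $(2,2,1)$. The exponents are constant on each component, so each cyclic quotient has type (A1) or (A2). In case (3), the branch curve lies in the union of the curve $f=0$ and the line at infinity. Either it has degree at most $4$, or the type is $(1,1,1,1,-4)$.

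In these cases, and in case (4), $X_{\bar k}$ is therefore generated by products of curves. Such products satisfy the Tate conjecture for divisors over every finitely generated field \cite[\S5]{Tate}, so (\ref{cor:tate}) applies.

For the sextics, the characteristic is not $2$, and K3 surfaces over finitely generated fields of such characteristic satisfy the Tate conjecture \cite[Theorem 1]{MP}. We conclude by (\ref{prp:sextic}) and (\ref{cor:tate}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bsd}]
A regular projective model of $C$ over $\PP^1_\F$ is a surface as in Theorem \ref{thm:main}(3) or (4), with $w=t$. By theorems of Artin, Grothendieck, Tate, Milne and Kato--Trihan, the Tate conjecture for this surface is equivalent to the rank part of the conjecture of Birch and Swinnerton-Dyer for the Jacobian of $C$. It also implies the finiteness of the Tate--Shafarevich group and the formula for the leading coefficient. See \cite{Ulmer} for an account of these implications.
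\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The Tate conjecture holds for $X$ by (\ref{cor:tate}), and it implies that $\operatorname{Br}(X)$ is finite \cite{MilneAT,Ulmer}. The decomposition in Theorem \ref{thm:motive} is defined over a finite extension of $\F$. So $h(X)$ lies in the thick tensor subcategory generated by Artin motives and motives of abelian varieties. Kahn \cite{Kahn} shows that, for a smooth projective variety over a finite field with such a motive, the Tate conjecture implies the remaining two assertions.
\end{proof}

\begin{thebibliography}{HYZ}
\bibitem[Ber]{Berger} L. Berger, \emph{Towers of surfaces dominated by products of curves and elliptic curves of large rank over function fields}, J. Number Theory \textbf{128} (2008).
\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).
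\bibitem[vG]{vG} B. van Geemen, \emph{Half twists of Hodge structures of CM-type}, J. Math. Soc. Japan \textbf{53} (2001).
\bibitem[vGI]{vGI} B. van Geemen and E. Izadi, \emph{Half twists and the cohomology of hypersurfaces}, Math. Z. \textbf{242} (2002).
\bibitem[HYZ]{HYZ} P. Hamacher, Z. Yang and X. Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, preprint.
\bibitem[Kah]{Kahn} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003).
\bibitem[Kim]{Kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005).
\bibitem[Lat]{Lat} R. Laterveer, \emph{A family of cubic fourfolds with finite-dimensional motive}, J. Math. Soc. Japan \textbf{70} (2018).
\bibitem[MP]{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015).
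\bibitem[Mi1]{MilneAT} J. S. Milne, \emph{On a conjecture of Artin and Tate}, Ann. of Math. \textbf{102} (1975).
\bibitem[Mi2]{MilneReport} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.
\bibitem[OAI]{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026), github.com/openai/math.
\bibitem[PU]{PU} R. Pries and D. Ulmer, \emph{Arithmetic of abelian varieties in Artin--Schreier extensions}, Trans. Amer. Math. Soc. \textbf{368} (2016).
\bibitem[Roi]{Roitman} A. A. Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Sb. \textbf{89} (1972).
\bibitem[SK]{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. \textbf{31} (1979).
\bibitem[Tat]{Tate} J. Tate, \emph{Conjectures on algebraic cycles in $\ell$-adic cohomology}, in Motives (Seattle, 1991), Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994.
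\bibitem[Ulm]{Ulmer} D. Ulmer, \emph{Curves and Jacobians over function fields}, in Arithmetic geometry over global function fields, Birkh\"auser, 2014.
\end{thebibliography}

\end{document}
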